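\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\hL}{\hat\Lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Os}{O^{*}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Solving degenerate semidefinite programs\\ by following geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

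\begin{document}

\begin{abstract}
Tropical methods solve nonarchimedean semidefinite programs with generic
valuations. We consider semidefinite programs without any assumption of
genericity, nondegeneracy, or strict complementarity. Suppose that the central
path stays within a polynomial factor of $k$ geodesics of the cone of positive
definite matrices. We give an algorithm that reaches accuracy $\mu$ in a number
of arithmetic operations that is linear in $k$ and polynomial in the order of
the matrices and in $\log\log(1/\mu)$. Up to such polynomial factors, it is
never slower than any feasible interior point method that follows arcs of
polynomial degree in the wide neighborhood, and it can be exponentially faster
than all of them. It also decides semidefinite feasibility exactly, over the
reals and over Puiseux series. The number $k$ can be exponential, so the
worst-case complexity of semidefinite feasibility remains open.
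\end{abstract}

\maketitle

\section{Introduction}

A semidefinite program asks to minimize a linear function over the positive
semidefinite matrices of an affine space. Interior point methods solve such a
program to accuracy $\mu$ in a number of iterations proportional to
$\log(1/\mu)$. This does not suffice for exact questions, which may require a
doubly exponentially small $\mu$.

Allamigeon, Gaubert, and Skomra~\cite{AGS} approached this difficulty through
the field of Puiseux series, where orders of magnitude become valuations. They
showed that feasibility reduces to a stochastic mean payoff game when the
valuations are generic. Such games have since been solved in quasipolynomial
time~\cite{OAIgames,SF}, and then in polynomial time by the search method
of~\cite{OAILP}; see~\cite{Comin} for an account. The paper~\cite{AGS} ends with
two questions: can genericity be relaxed, and can combinatorial methods handle
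real instances?

Both questions concern cancellation. For a generic instance, only the orders of
magnitude of the entries matter, in the basis in which the instance is written.
For a degenerate instance, the relevant basis is unknown. It may have
exponential algebraic degree, and it has to be found to exponentially many
digits.

\subsection*{Description of main results}

We show that this basis can be computed efficiently, one piece of the central
path at a time. A \emph{geodesic} is a curve of positive definite matrices that,
in some basis, is diagonal with logarithms varying linearly. For diagonal
matrices, geodesics are the line segments of tropical geometry.

Our main result (Theorem~\ref{th:main}) is an algorithm that crosses any part of
the central path lying near one geodesic at a cost polynomial in the order of
the matrices and in the \emph{logarithm} of the length of that part. The
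algorithm is given neither the geodesic nor its basis. The bound involves no
complementarity assumption, no singularity degree, and no condition number of
the optimal solution.

We derive two consequences. First, suppose that some feasible interior point
method reaches accuracy $\mu$ along $k$ polynomial arcs in the wide
neighborhood. Then our algorithm needs $k$ times a polynomial number of
operations (Theorem~\ref{th:arcs}). No converse holds
(Remark~\ref{rk:separation}). Second, we obtain an exact feasibility test for
arbitrary real and nonarchimedean pencils, with a polynomial cost per geodesic
(Theorem~\ref{th:feasibility}).

These results fall short of a polynomial bound for semidefinite feasibility. As
with the number of pivots of a simplex method, the number of geodesics can be
exponential. We do show that it is at most $c(m)\log\log(1/\mu)$ for matrices of
order $m$, whatever the data, if approximation within a factor $c(m)$ is allowed
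(Proposition~\ref{prop:uniform}).

\subsection*{Related work}

The closest results concern linear programming. Vavasis and Ye~\cite{VY} cross
the long straight parts of the central path in single steps. Allamigeon, Dadush,
Loho, Natura, and V\'egh~\cite{ADLNV} gave a method whose number of iterations is
within a polynomial factor of the number of segments of any piecewise linear
curve in the wide neighborhood. The tropical central path was studied
in~\cite{ABGJ}. We take from these works the idea of measuring complexity by
pieces of the central path. Theorem~\ref{th:arcs} is a semidefinite counterpart
of~\cite{ADLNV}, with an additional factor polynomial in $\log\log(1/\mu)$. We
know of no earlier result of this kind for semidefinite programming.
Lemma~\ref{le:sweep} plays the role of the crossover events of~\cite{VY}, and
the last stage of our predictor is a real version of Hensel lifting.

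Nesterov and Todd~\cite{NT} compared central paths with Riemannian geodesics, and
Permenter~\cite{Permenter} uses geodesic updates in an interior point method.
The resulting bounds are proportional to $\log(1/\mu)$. The classical analyses of
superlinear convergence are local and assume strict complementarity;
see~\cite{LSZ,Sim}. The iterative refinement of~\cite{MAST} avoids this
assumption, but each of its iterations calls a semidefinite programming solver.

Exact feasibility with $n$ variables and matrices of order $m$ can be decided in
$m^{O(\min(n,m^2))}$ arithmetic operations~\cite{PK}; see~\cite{HNS} for
algebraic algorithms for degenerate instances. The problem is at least as hard
as \textsc{PosSLP}, the sign problem for integers given by arithmetic
circuits~\cite{TV,ABKM}, and it lies in the counting hierarchy~\cite{Meiburg}.
Our passage from Puiseux series to real numbers follows Bodirsky, Loho, and
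Skomra~\cite{BLS}.

\section{Statement of the main theorem and an illustration}\label{sec:statement}

Let $\Sym$ be the space of real symmetric matrices of order $m\ge2$, with the
inner product $\ip XY=\tr(XY)$. Norms are Euclidean or Frobenius norms, and
$\log$ is the logarithm in base $2$. For positive definite matrices, we write
$X\approx_K Y$ if $K^{-1}Y\preceq X\preceq KY$.

The data are a subspace $L\subset\Sym$, given by a basis, and two matrices
$X_0,Y_0\succ0$. They define the dual pair of programs
\[
\min\{\ip{Y_0}{X}\colon X\in X_0+L,\ X\succeq0\},\qquad
\min\{\ip{X_0}{Y}\colon Y\in Y_0+L^\perp,\ Y\succeq0\}.
\]
The \emph{central path} is the smooth curve of feasible pairs with
$X(\mu)Y(\mu)=\mu I$, for $\mu>0$. We fix a sign $\sigma\in\{1,-1\}$ and put
$Z(s)\coloneqq2^{\sigma s}X(4^{-\sigma s})$. Optimization uses $\sigma=1$, and
our feasibility test will use $\sigma=-1$. The matrix $Z(s)$ is the unique
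positive definite solution of
\begin{equation}\label{eq:path}
Z\in2^{\sigma s}X_0+L,\qquad Z^{-1}\in2^{\sigma s}Y_0+L^\perp .
\end{equation}
It minimizes the self-concordant function
$f_s(X)\coloneqq2^{\sigma s}\ip{Y_0}{X}-\ln\det X$ on $2^{\sigma s}X_0+L$.

We call a positive definite point $X$ of this affine space \emph{certified at
$s$} if the Newton decrement of $f_s$ at $X$ is at most $1/4$. This can be tested
by linear algebra. It implies that $X\approx_2Z(s)$ and that Newton's method
converges quadratically from $X$ to $Z(s)$~\cite[Section~4.1]{Nesterov}. If
$\sigma=1$, then $2^{-s}X$ is feasible, and optimal up to $2m\cdot4^{-s}$.

\begin{definition}\label{def:straight}
Let $K\ge2$. A compact interval $\mathcal I$ is \emph{$K$-straight} if there are
an invertible matrix $h$ and a real matrix
$\Lambda=\diag(\lambda_1,\dots,\lambda_m)$ such that
\[
Z(s)\approx_K h\,2^{2s\Lambda}h^\top\qquad\text{for all }s\in\mathcal I .
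\]
Its \emph{gap} $\gamma$ is the least distance between distinct elements of
$\{\pm(\lambda_i+\lambda_j)\colon i\le j\}\cup\{\pm1\}$.
\end{definition}

We count the operations $+,-,\times,/$ and comparisons. We need square roots and
integer parts only for numbers with known bounds, and square roots only
approximately. They are obtained by bisection, repeated squaring, and Newton's
iteration.

\begin{theorem}\label{th:main}
Let $S\ge2$ and $D\ge1$ be integers with $X_0\approx_{2^D}I$ and
$Y_0\approx_{2^D}I$. Given the data, $\sigma$, $S$, and $D$, the deterministic
procedure \textsc{FollowPath} returns a matrix certified at $S$.

Suppose that $[0,S]$ is a union of $k$ intervals, each of which is $K$-straight
with gap $\gamma$ for some $K\le2^D$ and $\gamma$ such that
$\min(K,1/\gamma)\le\omega$, where $\omega\ge1$. Then the procedure performs at
most
\[
k\cdot\Poly(m,D,\omega,\log S)
\]
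arithmetic operations.
\end{theorem}

Thus a piece has polynomial cost in two situations. Either it is within a
polynomial factor of an arbitrary geodesic, or it is within an exponential
factor of a geodesic whose gap is not too small. Note that $\log S$ is doubly
logarithmic in the accuracy $4^{-S}$.

\begin{example}\label{ex:chain}
Consider the following variant of Khachiyan's example, with $m=2n$:
\[
\text{minimize }x_{n+1}\quad\text{subject to}\quad
\begin{bmatrix}1&x_i\\x_i&x_{i+1}\end{bmatrix}\succeq0\quad(1\le i\le n).
\]
On the central path $x_1=0$. Put $a_i\coloneqq x_{i+1}/(x_{i+1}-x_i^2)$. The
centrality equations give $a_1=1$, $a_i=1+a_{i-1}/2$, and $x_{n+1}=a_n\mu$.
Hence $x_i$ is a positive constant times $\mu^{2^{i-n-1}}$ for $i\ge2$. Moreover
$a_i<2$, so $x_i^2<x_{i+1}/2$, and every block is within a factor $4$ of its
diagonal. Therefore every interval is $4$-straight, although the gap is
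exponentially small.

Now apply a congruence by a dense matrix with entries and inverse bounded by
$2^{\Poly(m)}$. The sizes of the entries no longer reveal the structure, but
Definition~\ref{def:straight} is invariant under congruence. So the accuracy
$2^{-2^n}$ is still reached in $\Poly(n)$ operations.
\end{example}

The proof of Theorem~\ref{th:main} encodes the program by one linear subspace.
In the basis carried by the geodesic, this subspace is almost stationary, except
near polynomially many times. The velocity of the central path then reveals the
basis to a modest precision. Finally, stationarity forces certain coordinates of
the subspace to be extremely small. Setting them to zero gives a
well-conditioned system of equations for the basis, which we solve by Newton's
method.

\section{Preliminary results on central paths}

When a number $K\ge2$ is fixed, we write $a\lesssim b$ if $a\le(mK)^cb$ for an
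absolute constant $c$. We write $\Os(b)$ for a vector or matrix of norm
$\lesssim b$. A prime denotes the derivative divided by $\ln2$, so that
$(2^{ws})'=w2^{ws}$.

A set $B\subset\{1,\dots,N\}$ is a \emph{basic set} of a subspace
$W\subset\R^N$ if $W=\{x\colon x_{B^c}=z\,x_B\}$ for some matrix
$z=(z_{pq})_{p\notin B,\,q\in B}$. This matrix is the \emph{tableau} of $W$. A
basic set with all $|z_{pq}|\le2$ can be found in $\Poly(N)$
operations~\cite{Knuth}.

\subsection{Frames and states}

If $X\in2^{\sigma s}X_0+L$ and $Y\in2^{\sigma s}Y_0+L^\perp$, then $X-Z(s)$ is
orthogonal to $Y-Z(s)^{-1}$. Hence
\[
\ip{Z(s)}{Y}+\ip{X}{Z(s)^{-1}}=m+\ip XY .
\]
Apply this at time $0$ to $(X_0,Y_0)$, and at time $s+\tau$ to
$(2^{\sigma\tau}Z(s),2^{\sigma\tau}Z(s)^{-1})$. We obtain
\begin{equation}\label{eq:lipschitz}
Z(0)\approx_{2m8^D}I,\qquad Z(s+\tau)\approx_{2m2^{|\tau|}}Z(s).
\end{equation}

Let $E\coloneqq\Sym\times\R\times\Sym\times\R$, with the orthonormal coordinates
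given by the matrix entries. We encode the data by the subspace
\[
M\coloneqq\{(X,\alpha,Y,\beta)\in E\colon X-\alpha X_0\in L,\
Y-\beta Y_0\in L^\perp\}.
\]
A \emph{frame} is an invertible matrix $g$ of order $m$. Define
\[
\rho(g,s)(X,\alpha,Y,\beta)\coloneqq
(g^{-1}Xg^{-\top},\,2^{-\sigma s}\alpha,\,g^\top Yg,\,2^{-\sigma s}\beta),
\]
and $\rho(g)\coloneqq\rho(g,0)$. The \emph{state} at time $s$ in the frame $g$ is
$M(g,s)\coloneqq\rho(g,s)M$. Its \emph{center} is $C\coloneqq
g^{-1}Z(s)g^{-\top}$. With $L_g\coloneqq g^{-1}Lg^{-\top}$,
equation~\eqref{eq:path} gives
\begin{equation}\label{eq:state}
M(g,s)=\{(X,\alpha,Y,\beta)\colon X-\alpha C\in L_g,\
Y-\beta C^{-1}\in L_g^\perp\}.
\end{equation}
In particular, the state contains $(C,1,C^{-1},1)$. We also have
\begin{equation}\label{eq:cocycle}
M(g_1g_2,s+\tau)=\rho(g_2,\tau)M(g_1,s).
\end{equation}
If $\Lambda$ is diagonal, then $\rho(2^{\tau\Lambda},\tau)$ is a diagonal map
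with entries $2^{\tau w_p}$. Each \emph{weight} $w_p$ is $-\sigma$ or
$\pm(\lambda_i+\lambda_j)$.

The next lemma is the reason why no nondegeneracy assumption is needed.

\begin{lemma}\label{le:rigid}
If the center of $M(g,s)$ satisfies $C\approx_KI$, then for all $H\in\Sym$,
\[
\|H\|\lesssim\dist\bigl((H,0,-C^{-1}HC^{-1},0),\,M(g,s)\bigr).
\]
\end{lemma}

\begin{proof}
Applying $\rho(C^{1/2})$ distorts distances by a factor at most $K$, so we may
assume that $C=I$. Let $\pi$ and $\pi^\perp$ be the orthogonal projections onto
$L_g$ and $L_g^\perp$. The linear map
\[
(X,\alpha,Y,\beta)\mapsto\pi^\perp(X-\alpha I)-\pi(Y-\beta I)
\]
has operator norm at most $\sqrt{m+1}$. It vanishes on the state
by~\eqref{eq:state}, and it sends $(H,0,-H,0)$ to $H$.
\end{proof}

Write $Z(s)=G(s)G(s)^\top$, where $G(s)$ is upper triangular with positive
diagonal. The \emph{velocity} is the upper triangular matrix
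$A(s)\coloneqq G(s)^{-1}G'(s)$. Put $H\coloneqq A+A^\top=G^{-1}Z'G^{-\top}$.
Differentiating~\eqref{eq:path} shows that $H-\sigma I\in L_G$ and
$H+\sigma I\in L_G^\perp$. If $\pi$ is the projection onto $L_G$, this means that
\begin{equation}\label{eq:velocity}
A+A^\top=\sigma\bigl(I-2\pi(I)\bigr).
\end{equation}
Thus $A$ is obtained from $G$ by one projection, and $\|A\|\le\sqrt m$.

\subsection{The corrector}

The following lemma is a standard application of the ellipsoid method.

\begin{lemma}\label{le:correct}
There is a procedure $\textsc{Correct}(s,g,K)$ that, for an integer $s\in[0,S]$,
performs $\Poly(m,\log K,\log S)$ operations and either fails or returns a matrix
certified at $s$. It does not fail if $gg^\top\approx_KZ(s)$.
\end{lemma}

\begin{proof}
After a congruence, we may assume that $g=I$. Parametrize the affine space by the
coordinates of a basic set of $L$ with tableau entries at most $2$. Run the
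ellipsoid method~\cite{GLS} from a ball containing all the points of norm at most
$K\sqrt m$. Stop if the current point is certified. If it is not positive
definite, separate it from the positive definite cone. Otherwise, cut with the
gradient of $f_s$.

By self-concordance~\cite[Section~4.1]{Nesterov}, an uncertified point satisfies
$f_s-\min f_s\ge\frac14-\ln\frac54>0.02$. If $Z(s)\approx_KI$, the points at
distance at most $1/(10K)$ from $Z(s)$ satisfy $f_s-\min f_s<0.01$. These points
are never cut off. So a certified point is found within $\Poly(m,\log K)$
iterations, and we declare failure after that many.
\end{proof}

\section{Central paths and flows of subspaces}

\subsection{Diagonal flows}

Let $W\subset\R^N$ be a subspace and $w\in\R^N$. Put
$W(\tau)\coloneqq\diag(2^{\tau w})W$. For a fixed basic set, the tableau of
$W(\tau)$ has the entries $2^{\tau(w_p-w_q)}z_{pq}$.

\begin{lemma}\label{le:sweep}
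Every compact interval is a union of at most $N^2$ consecutive intervals, on each
of which $W(\tau)$ has a fixed basic set with tableau entries of modulus at most
$4^{N^2}$.
\end{lemma}

\begin{proof}
At the left endpoint, choose a basic set whose minor has maximal modulus. The
entries then have modulus at most $1$. We proceed by stages $j=0,1,\dots$, and
stage $j$ starts with entries of modulus at most $4^j$.

Increase $\tau$ until some entry $z_{pq}$ reaches modulus $2\cdot4^j$. This entry
has grown, so $w_p>w_q$. Replace $q$ by $p$ in the basic set. Up to sign, the new
entries have the forms
\[
1/z_{pq},\qquad z_{pq'}/z_{pq},\qquad z_{p'q}/z_{pq},\qquad
z_{p'q'}-z_{p'q}z_{pq'}/z_{pq}.
\]
Since $|z_{pq}|$ is maximal, they have modulus at most $4^{j+1}$. Each exchange
increases the integer $\sum_{q\in B}|\{i\colon w_i<w_q\}|$, which lies between
$0$ and $N^2-N$. So there are at most $N^2$ stages.
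\end{proof}

The bound on the entries is exponential. Only its logarithm enters the first
estimate below, which is essential for what follows.

\begin{lemma}\label{le:slow}
Let $\Pi(\tau)$ be the orthogonal projection onto $W(\tau)$. Suppose that
$\delta>0$ and that $[\tau-\delta,\tau+\delta]$ lies in one of the intervals of
Lemma~\ref{le:sweep}. If distinct weights differ by at least $\gamma$, then
\[
\|\Pi'(\tau)\|\le\frac1\delta\min\bigl(O(N^4),\,2^{O(N^3)-\gamma\delta/2}\bigr).
\]
\end{lemma}

\begin{proof}
For $|x|\le\delta$, let $V_x$ be the matrix whose columns span $W(\tau+x)$ and
whose rows indexed by $B$ form the identity. Put $\Delta\coloneqq\diag(2^{xw})$,
and let $\Delta_B$ be its restriction to $B$. Then $V_x=\Delta V_0\Delta_B^{-1}$
and $\Pi(\tau)=V_0(V_0^\top V_0)^{-1}V_0^\top$. Therefore
\[
\Delta\,\Pi(\tau)\,\Delta^{-1}=V_x\,(V_{-x}^\top V_x)^{-1}\,V_{-x}^\top .
\]
The matrix $V_{-x}^\top V_x$ is similar to $V_0^\top V_0\succeq I$, so its
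determinant is at least $1$. By Cramer's rule, the entries of the right-hand side
are bounded by some $\Omega=2^{O(N^3)}$, where we may take $\Omega\ge4$. Choosing
$x=\pm\delta$ gives
\[
|\Pi_{pq}(\tau)|\le\min\bigl(1,\ \Omega\,2^{-|w_p-w_q|\delta}\bigr).
\]

With $\mathsf w\coloneqq\diag(w)$, we have
$\Pi'=(I-\Pi)\mathsf w\Pi+\Pi\mathsf w(I-\Pi)$. The two terms are orthogonal, and
their difference is $\mathsf w\Pi-\Pi\mathsf w$. Hence
$\|\Pi'\|^2=\sum_{p,q}(w_p-w_q)^2\Pi_{pq}^2$. To conclude, put
$y\coloneqq|w_p-w_q|\delta$. We have $y\min(1,\Omega2^{-y})\le\log\Omega$ for all
$y\ge0$, and $y\,\Omega2^{-y}\le2\Omega\,2^{-\gamma\delta/2}$ for
$y\ge\gamma\delta$.
\end{proof}

\subsection{The drift of a straight interval}

Let $\mathcal I$ be $K$-straight, with $h$, $\Lambda$, and $\gamma$ as in
Definition~\ref{def:straight}. Let $\Pi_0(s)$ be the orthogonal projection onto
the state $M(h2^{s\Lambda},s)$. For $1\le i<m$, let $F_i\subset\R^m$ be the span
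of the unit vectors $e_1,\dots,e_i$, and let $\Pi_i(s)$ be the orthogonal
projection onto $2^{-s\Lambda}h^{-1}F_i$. We define the \emph{drift} as
\[
d(s)\coloneqq\sum_{i=0}^{m-1}\|\Pi_i'(s)\| .
\]
Each of these $m$ subspaces follows a diagonal flow in which distinct weights
differ by at least $\gamma$. Lemmas~\ref{le:sweep} and~\ref{le:slow} give the
following.

\begin{corollary}\label{co:drift}
There is a set $\mathcal B\subset\mathcal I$ of $O(m^4)$ points, including the
endpoints of $\mathcal I$, with the following property. If $s\in\mathcal I$ is at
distance at least $\delta>0$ from $\mathcal B$, then
\[
d(s)\le\delta^{-1}\min\bigl(m^c,\,2^{m^c-\gamma\delta/2}\bigr),
\]
where $c$ is an absolute constant.
\end{corollary}

When the drift is small, the velocity approximates a conjugate of the unknown
matrix $\Lambda$.

\begin{lemma}\label{le:velocity}
For $s\in\mathcal I$, put $r(s)\coloneqq2^{-s\Lambda}h^{-1}G(s)$. Then
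$r^\top r\approx_KI$ and
\[
A(s)=r(s)^{-1}\Lambda\,r(s)+\Os(d(s)).
\]
\end{lemma}

\begin{proof}
The matrix $C\coloneqq rr^\top$ is the center of $M(h2^{s\Lambda},s)$, and
$C\approx_KI$ by straightness. This proves the first claim. We have
$A=r^{-1}\Lambda r+v$ with $v\coloneqq r^{-1}r'$, so it remains to bound $v$.

Differentiating $(I-\Pi_0)(C,1,C^{-1},1)=0$ gives
\[
(I-\Pi_0)(C',0,-C^{-1}C'C^{-1},0)=\Pi_0'\,(C,1,C^{-1},1).
\]
By Lemma~\ref{le:rigid}, $\|C'\|\lesssim d$. Hence
$v+v^\top=r^{-1}C'r^{-\top}=\Os(d)$.

Since $G$ is upper triangular, the range of $\Pi_i$ is $rF_i$. Differentiating
$(I-\Pi_i)re_i=0$ gives $(I-\Pi_i)rve_i=\Pi_i're_i$. Thus
$\dist(ve_i,F_i)\lesssim d$ for all $i<m$, which bounds the strictly lower
triangular part of $v$. This part and $v+v^\top$ together determine $v$.
\end{proof}

\section{Algorithms}

\subsection{The predictor}

The predictor is given in Figure~\ref{fig:predict}. Its input is a matrix $X$
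certified at an integer time $s$, a number $K\in[2,2^D]$, and an integer $T\ge1$,
with $0\le s<s+T\le S$. It uses absolute constants $c_0$ and $c_1$. We stop it if
one of its steps cannot be completed within the time bound proved below.

\begin{figure}[ht]
\hrule\medskip
\begin{flushleft}\textbf{procedure} $\textsc{Predict}(s,X,K,T)$\end{flushleft}
\begin{enumerate}
\item Put $\varepsilon\coloneqq(mK)^{-c_0}/T$ and
$\eta\coloneqq\sqrt{\varepsilon T}$. Compute $\tilde G$ and $\tilde A$ with
$\|G(s)^{-1}\tilde G-I\|\le\varepsilon$ and $\|\tilde A-A(s)\|\le\varepsilon$.
\item Find $Q\approx_{2K}I$ with
$\|Q\tilde A-\tilde A^\top Q\|\le(mK)^{c_1}\varepsilon$. Deduce a matrix $P$ and
$\hL=\diag(\hat\lambda_1\le\dots\le\hat\lambda_m)$ such that
$\|P\|,\|P^{-1}\|\lesssim1$ and $P^{-1}\tilde AP=\hL+\Os(\varepsilon)$. Put
$g\coloneqq\tilde GP$.
\item Choose a basic set $B$ of $M_0\coloneqq M(g,s)$ whose tableau $z^0$ has
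entries of modulus at most $2$. For strictly upper triangular $u$, let $\Psi(z,u)$
be the tableau of the image under $\rho(I+u)$ of the subspace with tableau $z$.
\item Let $J\coloneqq\partial_u\Psi(z^0,0)$. Choose a basic set $R$ of the range
of $J$, again with entries of modulus at most $2$. It is a set of positions
$(p,q)$ of the tableau.
\item Let $w_p$ be the weights of $\rho(2^{\tau\hL},\tau)$. For $(p,q)\in R$, put
$y_{pq}\coloneqq0$ if $w_p-w_q>1/T$, and $y_{pq}\coloneqq z^0_{pq}$ otherwise.
\item Starting from $u=0$, apply $\lceil\log(2T\|\hL\|+\log(1/\eta))\rceil$
Newton steps to the square system $\Psi_R(z^0,u)=y$.
\item Return the frame
$\hat g\coloneqq g\,(I+u)\diag(2^{\lfloor T\hat\lambda_i\rfloor})$.
\end{enumerate}
\hrule
\caption{Predicting a frame for the central path at time $s+T$.}
\label{fig:predict}
\end{figure}

\begin{proposition}\label{prop:predict}
There are absolute constants $c_0,c_1,c_2$ with the following property. Suppose
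that $[s,s+T]$ is $K$-straight, with drift at most $(mK)^{-c_0}/T$ at every
point. Then \textsc{Predict} performs $\Poly(m,D,\log S)$ operations, and its
output satisfies
\[
\hat g\hat g^\top\approx_{(mK)^{c_2}}Z(s+T).
\]
\end{proposition}

\begin{proof}
The constants hidden in $\lesssim$ and $\Os$ do not depend on $c_0$. Since
$\eta=(mK)^{-c_0/2}$, every quantity $\Os(\eta)$ below can be made smaller than
any fixed power of $1/(mK)$ by choosing $c_0$ last. Note that
$\varepsilon\le\eta$.

\smallskip\noindent\emph{An approximate eigenbasis.}
To perform step~1, refine $X$ by Newton's method, take an approximate triangular
factor, and use~\eqref{eq:velocity}. This is possible because the projection onto
$L_{G(I+e)}$ differs from the one onto $L_G$ by $\Os(\|e\|)$ for small $e$.

Write $r=r(s)$. By Lemma~\ref{le:velocity},
$\tilde A=r^{-1}\Lambda r+\Os(\varepsilon)$, and so $\|\Lambda\|\lesssim1$. The
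matrix $(r^\top r)(r^{-1}\Lambda r)$ is symmetric. Hence, for a suitable $c_1$,
the convex set of solutions $Q$ in step~2 contains a ball of radius
$\gtrsim\varepsilon$ around $r^\top r$. The ellipsoid method finds a solution in
$\Poly(m,\log K,\log T)$ operations.

Factor $Q=Q_1^\top Q_1+\Os(\varepsilon)$. Then $Q_1\tilde AQ_1^{-1}$ is symmetric
up to $\Os(\varepsilon)$. Diagonalizing its symmetric part to precision
$\varepsilon$, for instance by Jacobi's method, gives $P$ and $\hL$, with
$\|\hL\|\lesssim1$. The matrix
$a\coloneqq2^{-s\Lambda}h^{-1}g=rP+\Os(\varepsilon)$ then satisfies
\begin{equation}\label{eq:intertwine}
\|a\|,\|a^{-1}\|\lesssim1,\qquad \Lambda a-a\hL=\Os(\varepsilon).
\end{equation}

\smallskip\noindent\emph{A nearby frame in which the state is almost stationary.}
For a matrix $v$ of order $m$, write $v_\tau\coloneqq2^{-\tau\hL}v\,2^{\tau\hL}$.
For $\tau\ge0$, this operation does not increase the moduli of the entries on or
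below the diagonal.

Let $\bar a$ be obtained from $a$ by setting to zero the entries $(i,j)$ with
$|\lambda_i-\hat\lambda_j|>\eta/T$. By~\eqref{eq:intertwine}, these entries are
$\Os(\varepsilon T/\eta)=\Os(\eta)$. For $0\le\tau\le T$, the remaining entries
satisfy $2^{\tau(\hat\lambda_j-\lambda_i)}=1+O(\eta)$. Hence
\[
2^{-\tau\Lambda}\,\bar a\,2^{\tau\hL}=a+\Os(\eta)\qquad(0\le\tau\le T).
\]
Factor $a^{-1}\bar a=U^*b$, where $U^*$ is upper triangular with unit diagonal and
$b$ is lower triangular. Since $a^{-1}\bar a=I+\Os(\eta)$, this factorization
exists and both factors are $I+\Os(\eta)$. Then $(b^{-1})_\tau=I+\Os(\eta)$ for
$\tau\ge0$. As $gU^*=h2^{s\Lambda}\bar ab^{-1}$, we get
\begin{equation}\label{eq:goodframe}
g\,U^*2^{\tau\hL}=h\,2^{(s+\tau)\Lambda}\bigl(a+\Os(\eta)\bigr)
\qquad(0\le\tau\le T).
\end{equation}
The bound on the drift gives $\|\Pi_0(s+\tau)-\Pi_0(s)\|\le\varepsilon T\le\eta$.
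Moreover, $M_0=\rho(a)M(h2^{s\Lambda},s)$. By~\eqref{eq:cocycle}
and~\eqref{eq:goodframe}, the projections onto $M(gU^*2^{\tau\hL},s+\tau)$ and
onto $M_0$ therefore differ by $\Os(\eta)$.

For a tableau $z$, or a part of it, let $z_T$ have the entries
$2^{T(w_p-w_q)}z_{pq}$. Let $z^*$ be the tableau of $M(gU^*,s)$. Then $z^*_T$ is
the tableau of $M(gU^*2^{T\hL},s+T)$, and we have proved that
\begin{equation}\label{eq:stationary}
z^*=z^0+\Os(\eta),\qquad z^*_T=z^0+\Os(\eta).
\end{equation}
We claim that
\begin{equation}\label{eq:residual}
y-z^*_R=\Os(\eta),\qquad (y-z^*_R)_T=\Os(\eta).
\end{equation}
Fix $(p,q)\in R$ and put $\xi\coloneqq2^{T(w_p-w_q)}$. If $\xi\le2$, then
$y_{pq}=z^0_{pq}$, and both estimates follow from the first part
of~\eqref{eq:stationary}. If $\xi>2$, then $y_{pq}=0$, and
\[
|z^*_{pq}|\le\xi|z^*_{pq}|\le2(\xi-1)|z^*_{pq}|=2|(z^*_T-z^*)_{pq}|\lesssim\eta .
\]

\smallskip\noindent\emph{The square system is well conditioned.}
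Split $\rho(I+u)$ into blocks according to $B$ and its complement. Then
$\Psi(z,u)=(\rho_{21}+\rho_{22}z)(\rho_{11}+\rho_{12}z)^{-1}$. So the first and
second derivatives of $\Psi$ are $\Os(1)$ on a ball of radius $\gtrsim1$ around
$(z^0,0)$.

Let $\dot\rho(u)$ be the derivative of $\rho$ at $I$ in the direction $u$. For
$x\in M_0$, we have $(\dot\rho(u)x)_{B^c}-z^0(\dot\rho(u)x)_B=(Ju)x_B$. Hence
\[
\dist(\dot\rho(u)x,M_0)\le\|Ju\|\,\|x\| .
\]
Let $C$ be the center of $M_0$. By~\eqref{eq:intertwine} and straightness,
$\|C\|,\|C^{-1}\|\lesssim1$. For $x=(C,1,C^{-1},1)$, we find
\[
\dot\rho(u)x=-(H,0,-C^{-1}HC^{-1},0),\qquad H\coloneqq uC+Cu^\top .
\]
Lemma~\ref{le:rigid} gives $\|H\|\lesssim\|Ju\|$. The matrix
$\nu\coloneqq C^{-1/2}uC^{1/2}$ is nilpotent, so $\tr(\nu^2)=0$ and
\[
\|C^{-1/2}HC^{-1/2}\|^2=\|\nu+\nu^\top\|^2=2\|\nu\|^2 .
\]
Therefore $\|u\|\lesssim\|Ju\|$. By the choice of $R$, we also have
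$\|Ju\|\lesssim\|(Ju)_R\|$. Consequently, $\partial_u\Psi_R$ is a square matrix
with inverse $\Os(1)$, at $(z^0,0)$ and on a ball of radius $\gtrsim1$ around
this point.

\smallskip\noindent\emph{The solution is accurate at time $s+T$.}
Consider the map
\[
\Phi_{z,y}(v)\coloneqq v-\partial_u\Psi_R(z,0)^{-1}\bigl(\Psi_R(z,v)-y\bigr).
\]
By~\eqref{eq:stationary} and~\eqref{eq:residual}, both $\Phi_{z^*,y}$ and
$\Phi_{z^*_T,y_T}$ move the origin by $\Os(\eta)$, and both are
$\frac12$-Lipschitz on a ball of radius $\gtrsim1$. So they preserve a common
ball around the origin, of radius $\zeta\lesssim\eta$.

The identity $(I+v)2^{T\hL}=2^{T\hL}(I+v_T)$ gives $\Psi(z,v)_T=\Psi(z_T,v_T)$.
It follows that
\[
\bigl(\Phi_{z^*,y}(v)\bigr)_T=\Phi_{z^*_T,y_T}(v_T).
\]
Hence $\Phi_{z^*,y}$ is a contraction of the set
$\{v\colon\|v\|\le\zeta,\ \|v_T\|\le\zeta\}$. Let $v^\circ$ be its fixed point,
and define $u^\circ$ by $I+u^\circ=U^*(I+v^\circ)$. By~\eqref{eq:cocycle},
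\[
\Psi_R(z^0,u^\circ)=\Psi_R(z^*,v^\circ)=y,\qquad u^\circ=\Os(\eta).
\]

The Newton iterates of step~6 satisfy
$\|u^{(j+1)}-u^\circ\|\lesssim\|u^{(j)}-u^\circ\|^2$. Since $u^\circ=\Os(\eta)$,
we get $\|u^{(j)}-u^\circ\|\le2^{-2^j}$. So the last iterate $u$ is within
$\eta\,2^{-2T\|\hL\|}$ of $u^\circ$. Writing $I+u=U^*(I+v)$, we deduce that
$v_T=\Os(\eta)$. By~\eqref{eq:goodframe},
\[
g\,(I+u)\,2^{T\hL}=gU^*2^{T\hL}(I+v_T)
=h\,2^{(s+T)\Lambda}\bigl(a+\Os(\eta)\bigr).
\]
Rounding the exponents in step~7 changes each column by a factor at most $2$. The
estimate on $\hat g\hat g^\top$ now follows from~\eqref{eq:intertwine} and
straightness at $s+T$.

Finally, step~6 makes $O(\log(mKT))$ iterations, and the powers of $2$ are
computed by repeated squaring. So every step has the claimed cost.
\end{proof}

\subsection{Complexity bound}

The procedure \textsc{FollowPath} starts with $s=0$ and
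$X\coloneqq\textsc{Correct}(0,I,2m8^D)$. While $s<S$, it makes the following
attempts.
\begin{itemize}
\item It computes a frame $g$ with $gg^\top\approx_2X$, and calls
$\textsc{Correct}(s+1,g,16m)$.
\item For all powers of two $K\in[2,2^D]$ and $T\in[1,S-s]$, it computes
$\hat g\coloneqq\textsc{Predict}(s,X,K,T)$, and calls
$\textsc{Correct}(s+T,\hat g,(mK)^{c_2})$.
\end{itemize}
It then moves to the latest time at which a certified matrix was found.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By~\eqref{eq:lipschitz} and Lemma~\ref{le:correct}, the initialization and the
first attempt always succeed. So the procedure terminates with a matrix certified
at $S$. Each iteration costs $\Poly(m,D,\log S)$ operations.

Consider one of the $k$ intervals, $\mathcal I$, and round its parameter $K$ up
to a power of two. Let $\mathcal B$ be as in Corollary~\ref{co:drift}. Suppose
that an iteration starts at a time $s\in\mathcal I$ at distance $\delta$ from
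$\mathcal B$. If $T\le\delta/2$, then $[s,s+T]$ lies in $\mathcal I$, at distance
at least $\delta/2$ from $\mathcal B$. By Proposition~\ref{prop:predict}, the
attempt with parameters $(K,T)$ succeeds as soon as
\[
2m^c\,T/\delta\le(mK)^{-c_0}\qquad\text{or}\qquad
2^{m^c-\gamma\delta/4}\le(mK)^{-c_0}.
\]
We use the first condition if $K\le2\omega$, and the second if
$1/\gamma\le\omega$. In both cases, the iteration advances by at least
$\max(1,\delta/\kappa)$, where $\kappa=\Poly(m,D,\omega)$.

The times with $2^j\le\delta<2^{j+1}$ form at most $2|\mathcal B|$ intervals of
length at most $2^{j+1}$. So $O(\kappa|\mathcal B|)$ iterations start at such
times. Likewise, $O(|\mathcal B|)$ iterations start with $\delta<1$. Summing over
$0\le j\le\log S$, we find that $O(\kappa m^4\log S)$ iterations start in
$\mathcal I$.
\end{proof}

\section{Comparison with interior point methods}

In this section $\sigma=1$. Let $p\ge1$ and $0<\theta\le1$. A
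\emph{$(p,\theta)$-arc} is a curve $(\mathsf X_\alpha,\mathsf
Y_\alpha)_{\alpha\in[0,1]}$ of strictly feasible pairs with three properties. Its
entries are polynomials of degree at most $p$ in $\alpha$. The function
$\mu_\alpha\coloneqq\ip{\mathsf X_\alpha}{\mathsf Y_\alpha}/m$ is monotone. The
curve stays in the wide neighborhood, meaning that
$\lambda_{\min}(\mathsf X_\alpha\mathsf Y_\alpha)\ge\theta\mu_\alpha$. The case
$p=1$ covers straight steps in any search direction, and larger $p$ covers
higher-order predictors. We do not require that the arcs be efficiently
computable.

\begin{theorem}\label{th:arcs}
Suppose that the ranges of $\mu_\alpha$ along $k$ such arcs cover $[4^{-S},1]$.
There is $D_0=\Poly(m,p,\log(1/\theta))$ such that, for every admissible
$D\ge D_0$, the procedure \textsc{FollowPath} performs at most
$k\cdot\Poly(m,p,D,\log S)$ arithmetic operations.
\end{theorem}

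\begin{proof}
Write $\simeq$ for equality up to a factor $2^{\Poly(m,p,\log(1/\theta))}$. We
show that the times corresponding to one arc are covered by $\Poly(m,p)$
intervals that are straight up to such a factor, with gap at least $1/p$.
Theorem~\ref{th:main} then applies with $\omega=p$.

We may assume that $\mu_\alpha$ is nondecreasing. For $\mu=\mu_\alpha$,
orthogonality gives
$\ip{\mathsf X_\alpha}{Y(\mu)}+\ip{X(\mu)}{\mathsf Y_\alpha}=2m\mu$. Hence
$\mathsf X_\alpha\preceq2mX(\mu)$ and $\mathsf Y_\alpha\preceq2mY(\mu)$. Since
$\mathsf X_\alpha\succeq\theta\mu\mathsf Y_\alpha^{-1}$, we get
$\mathsf X_\alpha\approx_{2m/\theta}X(\mu_\alpha)$. By~\eqref{eq:lipschitz},
$X(\mu')\preceq2mX(\mu)$ for $\mu'\le\mu$. Therefore, for every vector $v$,
\begin{equation}\label{eq:monotone}
v^\top\mathsf X_\alpha v\simeq\max_{0\le\beta\le\alpha}v^\top\mathsf X_\beta v .
\end{equation}

A symmetric matrix polynomial of degree at most $2p$ that is positive
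semidefinite on $[0,1]$ has the form
\[
V(\beta)V(\beta)^\top+\beta(1-\beta)W(\beta)W(\beta)^\top,
\]
where $V=\sum_jV_j\beta^j$ and $W=\sum_jW_j\beta^j$ are rectangular matrix
polynomials of degree at most $p$~\cite{DS}. We apply this to $\mathsf X_\beta$.
For a vector polynomial $f=\sum_jf_j\beta^j$ of degree at most $p$, the maxima of
$\|f\|$ on $[0,\alpha]$ and on $[\alpha/4,\alpha/2]$ are both within a factor
$2^{O(p)}$ of $\max_j\|f_j\|\alpha^j$. On the latter interval,
$\beta(1-\beta)\ge\alpha/8$. So~\eqref{eq:monotone} gives
\[
\mathsf X_\alpha\simeq\sum_jV_jV_j^\top\alpha^{2j}
+\sum_jW_jW_j^\top\alpha^{2j+1}=F\diag(\alpha^{n_1},\dots,\alpha^{n_N})F^\top,
\]
where $F$ has $N=m(2p+2)$ columns and the $n_i$ are integers in $[0,2p+1]$.

Choose $\alpha_0>0$ so small that $\mu_\alpha$ varies by a factor at most $2$ on
$[0,\alpha_0]$. Apply Lemma~\ref{le:sweep} to the column space of
$\diag(\alpha^{n_i/2})F^\top$, with $\tau=\log\alpha$ and
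$\alpha\in[\alpha_0,1]$. On each of at most $N^2$ intervals, we obtain a set $B$
of $m$ columns such that
\[
\mathsf X_\alpha\simeq F_B\diag(\alpha^{n_i})_{i\in B}\,F_B^\top .
\]

By orthogonality, $\mu_\alpha$ is a polynomial of degree at most $p$. It is
positive and nondecreasing, so it is within a factor $2^{O(p)}$ of the largest
modulus of its monomials. After subdividing at $p$ more points, we thus have
$\mu_\alpha\simeq c\,\alpha^{n_0}$ on each interval, with $c>0$ and
$0\le n_0\le p$.

If $n_0=0$, then $Z(s)$ is constant up to $\simeq$ on the corresponding times,
by~\eqref{eq:lipschitz}, and we take $\Lambda=0$. The same applies to
$[0,\alpha_0]$. If $n_0\ge1$, substituting $\mu=4^{-s}$ gives
$Z(s)\simeq h2^{2s\Lambda}h^\top$ with $\lambda_i=\frac12-n_i/n_0$. In every case,
the gap is at least $1/p$.
\end{proof}

\begin{remark}\label{rk:separation}
The converse fails. In Example~\ref{ex:chain}, if $p\le2^{n-3}$, some diagonal
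entry of $X(\mu)$ is proportional to $\mu^e$ with $1/(4p)<e\le1/(2p)$. On each
interval of the preceding proof with $n_0\ge1$, this entry is, up to $\simeq$, a
maximum of $m$ monomials with exponents $n_i/n_0$. These exponents differ from $e$
by at least $1/(4p)$. So one arc covers a time $\Poly(m,p,\log(1/\theta))$, and at
least $S/\Poly(m,p,\log(1/\theta))$ arcs are needed. In contrast,
\textsc{FollowPath} performs $\Poly(m,\log S)$ operations.
\end{remark}

\section{The nonarchimedean feasibility problem}

Let $\K$ be the real closed field of Puiseux series in a large parameter $t$. Let
$Q^{(1)},\dots,Q^{(n)}$ be symmetric matrices of order $q$ with entries in
$\Z[t]$. The coefficients and the exponents are written in binary, and $\ell$
denotes the total length of the input. The problem studied in~\cite{AGS} is to
decide whether the cone
\[
\mathcal S\coloneqq\{x\in\K_{\ge0}^n\colon
Q(x)\coloneqq x_1Q^{(1)}+\dots+x_nQ^{(n)}\succeq0\}
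\]
contains a nonzero point. We make no assumption on the matrices. In particular,
the problem includes the feasibility of a real affine pencil with integer
entries. To see this, homogenize with a variable $x_0$, write each variable as a
difference of two nonnegative ones, and bound the sum of the latter by $tx_0$.

\begin{theorem}\label{th:feasibility}
With $\Poly(\ell)$ arithmetic operations, one can compute a subspace $L$ of
symmetric matrices of order $m=n+q$ and an integer $S\le2^{\Poly(\ell)}$ with the
following property. Let $X$ be certified at $S$ for the data $L$, $X_0=Y_0=I$, and
$\sigma=-1$. Then $\mathcal S\ne\{0\}$ if and only if $X\succ2^{-S}I$.

Consequently, if $k$, $D$, and $\omega$ are as in Theorem~\ref{th:main} for these
data, then the problem is decided in $k\cdot\Poly(\ell,D,\omega)$ arithmetic
operations. It is also decided in time $\Poly(k,\ell,D,\omega)$ by a Turing
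machine with an oracle for \textsc{PosSLP}.
\end{theorem}

\begin{proof}
Consider the formula, with free variables $t$ and $v$, stating that
$Q(x)\succeq vI$ for some $x$ in the standard simplex. It has two blocks of
quantifiers. By effective quantifier elimination~\cite[Theorem~14.16]{BPR}, it is
equivalent to a quantifier-free formula whose polynomials have degrees and
bit-sizes $2^{\Poly(\ell)}$. As in~\cite{BLS}, Cauchy's root bound gives a number
$t_0=2^{2^{\Poly(\ell)}}$ such that $\mathcal S\ne\{0\}$ if and only if
$v^*\ge0$. Here $v^*$ is the maximum of $\lambda_{\min}(Q(x))$ over the real
simplex at $t=t_0$.

The same bound gives $\epsilon=2^{-2^{\Poly(\ell)}}$ such that $v^*<0$ implies
$v^*<-\epsilon$. We may also require that $\epsilon\le1/(4m)$ and
$\sum_j\|Q^{(j)}(t_0)\|\le1/\epsilon$. Both $t_0$ and $\epsilon$ are computed by
repeated squaring. With $t=t_0$, put
\[
L\coloneqq\Bigl\{\diag(x)\oplus\Bigl(Q(x)+\epsilon\sum_jx_j\,I\Bigr)\colon
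x\in\R^n\Bigr\},\qquad S\coloneqq3\log(1/\epsilon)+1 .
\]

We have $X-2^{-S}I\in L$. If this matrix is positive definite, then
$v^*>-\epsilon$, and so $v^*\ge0$.

Conversely, suppose that $v^*\ge0$. Adding $\epsilon^2/2$ to each coordinate of a
maximizer gives $X^*\in L$ with $X^*\succeq(\epsilon^2/2)I$ and
$\tr X^*\le\epsilon^{-3}$. By~\eqref{eq:path},
$\ip{X^*}{Z(S)^{-1}}=2^{-S}\tr X^*$. Hence $Z(S)\succeq2^SX^*/\tr X^*$, and
\[
X\succeq\tfrac12Z(S)\succeq2^{S-2}\epsilon^5I\succ2^{-S}I .
\]

The bound on the number of operations follows from Theorem~\ref{th:main}. For the
last claim, represent each number as a quotient of two arithmetic circuits, and
use the oracle for comparisons~\cite{ABKM}.
\end{proof}

\section{Concluding remarks}

We have shown that neither cancellations nor the failure of strict
complementarity prevent a semidefinite program from being solved at polynomial
cost per geodesic piece of its central path. The only ingredients are linear
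algebra, convex optimization at polynomial precision, and Newton's method.

We have not obtained a polynomial bound in the worst case. The linear programs
of~\cite{ABGJ} already have central paths with exponentially many pieces. For
generic instances, game algorithms skip these pieces, because the basis is known
in advance. Our predictor finds the basis, but it is only guaranteed to do so one
piece at a time. Combining the two abilities would place semidefinite
feasibility in $\mathrm P^{\textsc{PosSLP}}$, matching the lower bound
of~\cite{TV}.

A second question is whether $\omega$ can be removed from Theorem~\ref{th:main}.
Our bound is not polynomial for a piece on which $K$ and $1/\gamma$ are both
exponential.

\appendix

\section{A bound that does not depend on the data}

The next result shows that the parameters of Theorem~\ref{th:main} do not hide a
condition number. We make no attempt to estimate the constant.

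\begin{proposition}\label{prop:uniform}
For every $m$ there is $c(m)$ such that, for all data and all $S\ge2$, the
interval $[0,S]$ is a union of at most $c(m)\log S$ intervals that are
$c(m)$-straight.
\end{proposition}

\begin{proof}
Here $c$ denotes constants depending only on $m$. In the frame $G(s)$, and with
time counted from $s$, the path is that of the data $(L(s),I,I)$, where
$L(s)\coloneqq L_{G(s)}$. By~\eqref{eq:velocity}, the velocity is a polynomial
function $A(L(s))$ of the projection onto $L(s)$. So $L(s)$ is a trajectory of a
polynomial vector field $\mathcal V$ on a Grassmannian, which is compact.

By~\eqref{eq:path}, the trajectories form a semialgebraic family when
parametrized by $2^s$. Hence each has length at most $c$, and
$\|\mathcal V(L(s))\|$ has at most $c$ intervals of monotonicity. The function
\[
\varphi(R)\coloneqq\sup_{L(0)}\ \min_{0\le s\le\log R}\|\mathcal V(L(s))\|
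\]
is semialgebraic, and $\varphi(R)\le c/\log R$. A bounded semialgebraic function
tending to zero decays like a power, so $\varphi(R)\le cR^{-1/c}$.

Let $s$ be at distance $\delta$ from the endpoints of its interval of
monotonicity in $[0,S]$. The minimum of $\|\mathcal V\|$ on one of
$[s-\delta,s]$ and $[s,s+\delta]$ is attained at $s$. Thus
$\|\mathcal V(L(s))\|\le c2^{-\delta/c}$. By the \L{}ojasiewicz inequality,
$L(s)$ is within $c2^{-\delta/c}$ of a zero $L_0$ of $\mathcal V$. Put
$A_0\coloneqq A(L_0)$. If $\delta\ge c$, Gronwall's lemma gives
\[
\|2^{-\tau A_0}G(s)^{-1}G(s+\tau)-I\|\le\tfrac12\qquad(0\le\tau\le\delta/c).
\]

For the data $(L_0,I,I)$, the triangular factor is exactly $2^{\tau A_0}$. So
$x\mapsto x^{A_0}$ belongs to a fixed semialgebraic family. The eigenvalues of
the triangular matrix $A_0$ therefore lie in a finite set of rationals depending
only on $m$. Moreover, $A_0$ is diagonalizable, since a Jordan block would make
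the logarithm semialgebraic. Its spectral projections are polynomials in $A_0$
with bounded coefficients, and $\|A_0\|\le\sqrt m$. Hence
$A_0=P\Lambda P^{-1}$ with $\Lambda$ diagonal and $\|P\|,\|P^{-1}\|\le c$.

It follows that $[s,s+\delta/c]$ is $c$-straight, with
$h=G(s)P2^{-s\Lambda}$. Intervals of length $1$ are $4m$-straight
by~\eqref{eq:lipschitz}. Each interval of monotonicity is covered by $c\log S$
intervals of these two kinds.
\end{proof}

\end{document}
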